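\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mass}{\mathsf{m}}
\newcommand{\Har}{\operatorname{Har}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
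\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Exponential Functors, $S$-matrices and local observables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fock space of a factorising $S$-matrix turns disjoint unions of sets of rapidities into tensor products, just as the exponential functor of an involutive $R$-matrix turns direct sums into tensor products. We show that a form of this law persists on complex neighbourhoods of width $1/n$, where $n$ is the particle number, and deduce a nuclear norm estimate for $S$-symmetric Hardy functions.

We then prove the modular nuclearity condition, above an explicit splitting distance, for every regular factorising $S$-matrix without bound states. Neither a condition on $S(0)$ nor analytic intertwiners are needed. This gives local observables and solves the inverse scattering problem for the $O(N)$ sigma models, $N \geq 3$, a case left open by Alazzawi and Lechner.
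\end{abstract}

\maketitle

\section{Introduction}
There are two halves to this paper. The first concerns the Fock space of a factorising $S$-matrix, i.e.\ of a unitary solution $S(\theta) \in \End(\cK \otimes \cK)$ to the Yang-Baxter equation with spectral parameter (see Def.~\ref{def:S}). Constant solutions are involutive $R$-matrices. Pennig related these to exponential functors in \cite{Pennig}: the spaces $F^R(V)$ of $R$-symmetric tensors satisfy
\[
	F^R(V \oplus W) \cong F^R(V) \otimes F^R(W)\ ,
\]
and the isomorphism is a normalised sum over shuffles. A similar law holds for $S$-matrices, with sets of rapidities in place of vector spaces, and we prove a related estimate for holomorphic functions.

The second half applies the estimate to the inverse scattering problem in two-dimensional quantum field theory, which asks for a local theory with a prescribed $S$-matrix. Following an idea of Schroer \cite{Schroer}, one first constructs from $S$ a von Neumann algebra $\cM$ of observables in a wedge \cite{LS}. The observables in a double cone of width $s$ are then the elements of $\cM$ that commute with its translate $U_s \cM U_s^*$. The difficulty is to show that there are any besides the scalars. By work of Buchholz and Lechner \cite{BL} it suffices to check that the map
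\[
	\Xi(s) \colon \cM \to \cH \quad , \quad A \mapsto \Delta^{1/4} U_s A \Omega
\]
is nuclear, where $\Delta$ is the modular operator of $\cM$ with respect to the vacuum~$\Omega$. This is the modular nuclearity condition of \cite{BDL}. Our main result is the following.

\begin{theorem} \label{thm:main}
Let $S$ be a regular $S$-matrix on $\cK$ with constants $\kappa$ and $M$ (Def.~\ref{def:S}). Let $d = \dim(\cK)$, let $m$ be the smallest mass and put
\[
	s_* = \frac{1}{m} \log \frac{80\,d\,M}{\kappa}\ .
\]
\begin{enumerate}[a)]
	\item The map $\Xi(s)$ is nuclear for all $s > s_*$. Its nuclear norm is $1 + O(e^{-ms})$ as $s \to \infty$ (Thm.~\ref{thm:nuclearity}).
	\item The vacuum is cyclic for the algebra of every double cone of width $s > s_*$ (Thm.~\ref{thm:cyclic}).
	\item If all masses are equal, then the theory is asymptotically complete and its two-particle $S$-matrix is $S$ (Cor.~\ref{cor:scattering}).
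	\item For every $N \geq 3$ these statements apply to the $S$-matrix of the $O(N)$ sigma model (Cor.~\ref{cor:ON}).
\end{enumerate}
\end{theorem}

Modular nuclearity holds at all distances for the free field and the Ising model \cite{BL, Lechner05}. Lechner treated the regular scalar $S$-matrices with $S(0) = -1$ in \cite{Lechner08}. After the correction of an estimate in \cite{AL}, that result holds above a minimal distance. Models of Federbush type were obtained by a different method in \cite{Tanimoto}.

For matrix valued $S$ the closest earlier work is that of Alazzawi and Lechner \cite{AL}. They proved that each $n$-particle component $\Xi_n(s)$ is nuclear, but their bounds are not summable over $n$. To improve them they invoke the Pauli principle. This requires a sign condition on $S(0)$, together with analytic intertwiners between the representations of the symmetric groups defined by $S$ and by a constant $R$-matrix. They found such intertwiners for a class of diagonal $S$-matrices. For the $O(N)$ sigma models of \cite{ZZ} the existence of the intertwiners, and with it that of local observables, remained conjectural. We know of no later work closing this gap. Thm.~\ref{thm:main} bypasses the intertwiners, and it also covers the regular scalar $S$-matrices with $S(0) = +1$.

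Exponential functors illustrate why no Pauli principle is needed. If $R$ has rescaled Thoma parameters $(a,b)$ in the sense of \cite{LPW}, then
\[
	\sum_{n} \dim F^R_n(V)\, t^n = \left( \frac{\prod_j (1 + b_j t)}{\prod_i (1 - a_i t)} \right)^{\dim(V)}\ .
\]
The Pauli principle is the condition $a = 0$, which singles out the finite-dimensional functors classified in \cite{Pennig}. The $n$-particle wave functions in the range of $\Xi(s)$ are controlled on a tube of width about $1/n$, so they involve about $n$ modes per particle. A full tensor power then has dimension about $n^n$. The dimension of $F_n^R(V)$ with $\dim(V) \leq Cn$, however, is at most exponential in $n$ whatever the Thoma parameters are. An exponential is compensated by the factor $e^{-nms}$ coming from the mass gap.

Sec.~\ref{sec:functor} gives an analogous count for non-constant $S$, and it is the main new step. Sec.~\ref{sec:local} supplies the tube. The strategy of factorising $\Xi_n(s)$ through a Hardy space is that of \cite{Lechner08, AL}, where bounds of the kind we need already appear. We give a short direct proof of them that avoids the combinatorics of contractions.

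\section{The Exponential Functor of an $S$-matrix} \label{sec:functor}
Fix a Hilbert space $\cK$ of finite dimension $d$ with an orthonormal basis $(e_\alpha)$, an involution $\alpha \mapsto \bar{\alpha}$ of the index set and masses $m_\alpha = m_{\bar\alpha} > 0$. Let $\mass e_\alpha = m_\alpha e_\alpha$ and $m = \min_\alpha m_\alpha$. For $X \in \End(\cK \otimes \cK)$ we write $X^{\alpha\beta}_{\gamma\eta} = \langle e_\alpha \otimes e_\beta, X (e_\gamma \otimes e_\eta) \rangle$. The next definition follows \cite{LS, AL}. In this convention free bosons correspond to the tensor flip.

\begin{definition} \label{def:S}
An \emph{$S$-matrix} is a bounded continuous $\End(\cK \otimes \cK)$-valued function $S$ on the strip $0 \leq \im \zeta \leq \pi$, holomorphic in the interior, such that for all $\theta, \theta' \in \R$:
\begin{enumerate}[a)]
	\item $S(\theta)^* = S(\theta)^{-1} = S(-\theta)$,
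	\item with $S_1 = S \otimes \id_{\cK}$ and $S_2 = \id_{\cK} \otimes S$ we have
	\[
		S_1(\theta)\, S_2(\theta + \theta')\, S_1(\theta') = S_2(\theta')\, S_1(\theta + \theta')\, S_2(\theta)\ ,
	\]
	\item $S^{\alpha\beta}_{\gamma\eta}(i\pi - \theta) = S^{\bar\gamma\alpha}_{\eta\bar\beta}(\theta)$ and $S^{\alpha\beta}_{\gamma\eta}(\theta) = S^{\bar\eta\bar\gamma}_{\bar\beta\bar\alpha}(\theta)$,
	\item $S(\theta)(\mass \otimes \id_{\cK}) = (\id_{\cK} \otimes \mass) S(\theta)$.
\end{enumerate}
It is \emph{regular} if for some $0 < \kappa \leq \frac{\pi}{2}$ it extends to a bounded continuous function on $-\kappa \leq \im \zeta \leq \pi$ that is holomorphic in the interior. We then put
\[
	M = \sup \{ \lVert S(\zeta) \rVert \ :\ \lvert \im \zeta \rvert \leq \kappa \} \geq 1\ .
\]
\end{definition}

From now on $S$ is regular. Since it is unitary on the real line, the three lines theorem gives
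\begin{equation} \label{eqn:three_lines}
	\lVert S(\zeta) \rVert \leq M^{\lvert \im \zeta \rvert / \kappa} \qquad \text{for } \lvert \im \zeta \rvert \leq \kappa\ .
\end{equation}

Let $X \subset \R$ be a Borel set. By a) and b) there is a unitary representation $\rho^{(n)}$ of the symmetric group $\Sym_n$ on $L^2(X^n, \cK^{\otimes n})$, in which the transposition of $k$ and $k+1$ sends $\Psi$ to
\begin{equation} \label{eqn:rep}
	\theta \mapsto S_k(\theta_{k+1} - \theta_k)\, \Psi(\theta_1, \dots, \theta_{k+1}, \theta_k, \dots, \theta_n)
\end{equation}
(see \cite{LM}). Here $S_k$ acts on the tensor factors $k$ and $k+1$. Let $F^S_n(X)$ be the subspace of invariant vectors, let $F^S_0(X) = \C$ and let $F^S(X)$ be the Hilbert space sum of all $F^S_n(X)$. We abbreviate $\cH_n = F^S_n(\R)$ and $\cH = F^S(\R)$, and we denote the norm of $\cK^{\otimes n}$ by $\lvert \,\cdot\, \rvert$. For $\Psi \in F^S_n(X)$ the function $\theta \mapsto \lvert \Psi(\theta) \rvert$ is symmetric.

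The following lemma is the counterpart of the exponential law in \cite[Sec.~2.3]{Pennig}.

\begin{lemma} \label{lem:exponential}
Let $X, Y \subset \R$ be disjoint Borel sets. The maps $\Psi \mapsto \binom{n}{i}^{1/2}\, \Psi|_{X^i \times Y^j}$ combine to a unitary isomorphism
\[
	\tau^n_{X,Y} \colon F^S_n(X \cup Y) \to \bigoplus_{i+j = n} F^S_i(X) \otimes F^S_j(Y)\ .
\]
\end{lemma}

\begin{proof}
The restriction of $\Psi$ to $X^i \times Y^j$ is invariant under $\Sym_i \times \Sym_j$ and therefore lies in $F^S_i(X) \otimes F^S_j(Y)$. The set $(X \cup Y)^n$ is a disjoint union of permuted copies of the sets $X^i \times Y^j$, one for each coset in $\Sym_n/(\Sym_i \times \Sym_j)$. As $\lvert \Psi \rvert$ is symmetric, $\tau^n_{X,Y}$ is an isometry. Given $\Phi \in F^S_i(X) \otimes F^S_j(Y)$, extend it by zero. Then $\binom{n}{i}^{-1/2} \sum_\sigma \rho^{(n)}(\sigma)\Phi$, with $\sigma$ running through a set of coset representatives, is a preimage of $\Phi$.
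\end{proof}

\subsection{Cells of rapidities}
We will apply the exponential law to a partition of $\R$ whose mesh depends on the particle number. Fix $n \geq 1$ and let
\[
	r = \frac{\kappa}{4n} \quad , \quad I_j = \left[ (j - \tfrac12) r, (j + \tfrac12) r \right) \quad \text{for } j \in \Z\ .
\]
For $\bj \in \Z^n$ let $C_{\bj} = I_{j_1} \times \dots \times I_{j_n}$ and let $N_{\bj}$ be the number of distinct rearrangements of $\bj$. Denote by $J_n \subset \Z^n$ the set of non-decreasing tuples. For $\bj \in J_n$ define
\[
	\tau_{\bj} \colon \cH_n \to L^2(C_{\bj}, \cK^{\otimes n}) \quad , \quad \Psi \mapsto N_{\bj}^{1/2}\, \Psi|_{C_{\bj}}\ .
\]
These are the components of the iterated isomorphism from Lemma~\ref{lem:exponential}. As in its proof, the symmetry of $\lvert \Psi \rvert$ yields $\sum_{\bj \in J_n} \lVert \tau_{\bj} \Psi \rVert^2 = \lVert \Psi \rVert^2$. Hence
\begin{equation} \label{eqn:resolution}
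	\sum_{\bj \in J_n} \tau_{\bj}^* \tau_{\bj} = \id_{\cH_n}
\end{equation}
in the strong topology. Although the mesh shrinks with $n$, the weighted number of terms in this sum is only exponential.

\begin{lemma} \label{lem:count}
Let $y_j = \sup \{ e^{-\theta^2/2} : \theta \in I_j \}$. Then
\[
	\sum_{\bj \in J_n} y_{j_1} \cdots y_{j_n} \leq 2 \left( \frac{35}{\kappa} \right)^n\ .
\]
\end{lemma}

\begin{proof}
Put $B = 11/\kappa$. Comparison with the Gaussian integral shows that $\sum_j y_j \leq 3 + \sqrt{2\pi}/r \leq 3 + Bn$. The sum in the statement is the coefficient of $t^n$ in $\prod_j (1 - t y_j)^{-1}$. For $t = (1+B)^{-1}$ we have $t/(1-t) = 1/B$. Since $y_j \leq 1$, the coefficient is at most
\[
	t^{-n} \exp\Big( \frac{t}{1-t} \sum_j y_j \Big) \leq e^{3/B} \big( e\,(1+B) \big)^n\ .
\]
Finally, $\kappa \leq \frac{\pi}{2}$ implies $e^{3/B} < 2$ and $e\,(1+B) < 35/\kappa$.
\end{proof}

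\subsection{The exponential law for Hardy functions}
Let $p_k = -i\,\partial/\partial\theta_k$, acting on $L^2(\R^n, \cK^{\otimes n})$. For $\lambda \in \R^n$ the positive operator $e^{\lambda \cdot p}$ is a Fourier multiplier, which continues a function from $\theta$ to $\theta - i\lambda$. We set $\lVert e^{\lambda \cdot p} \Psi \rVert = \infty$ if $\Psi$ is not in its domain.

\begin{definition}
The \emph{$S$-symmetric Hardy space} $\Har_n$ consists of all $\Phi \in \cH_n$ with
\[
	\lVert \Phi \rVert_{\Har} = \sup \{ \lVert e^{\mu \cdot p} \Phi \rVert \ :\ \mu \in [-r,r]^n \} < \infty\ .
\]
\end{definition}

By Fourier inversion each $\Phi \in \Har_n$ extends holomorphically to the tube $\cT_n = \R^n + i(-r,r)^n$, and Plancherel's theorem gives
\begin{equation} \label{eqn:bergman}
	\int_{\cT_n} \lvert \Phi \rvert^2 \leq (2r)^n\, \lVert \Phi \rVert^2_{\Har}
\end{equation}
with respect to Lebesgue measure on $\C^n$. Let $D_j \subset \C$ be the open disc with centre $jr$ and radius $r$, and let $D_{\bj} = D_{j_1} \times \dots \times D_{j_n} \subset \cT_n$. Denote by $B_{\bj}$ the Hilbert space of square integrable holomorphic functions $D_{\bj} \to \cK^{\otimes n}$.

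The next lemma says that $\tau_{\bj}$ remains under control off the real domain, even though $N_{\bj}$ can be as large as $n!$.

\begin{lemma} \label{lem:complex_law}
For $\bj \in J_n$ the map $\Har_n \to B_{\bj}$, $\Phi \mapsto N_{\bj}^{1/2}\, \Phi|_{D_{\bj}}$ has norm at most $(4r)^{n/2} M^{n/4}$.
\end{lemma}

\begin{proof}
For $\zeta \in \cT_n$ we have $\lvert \im (\zeta_{k+1} - \zeta_k) \rvert < 2r = \kappa/2n$. The invariance of $\Phi$ under \eqref{eqn:rep} therefore extends to $\cT_n$ by analytic continuation, and $\lVert S(\zeta_{k+1} - \zeta_k) \rVert \leq M^{1/2n}$ by \eqref{eqn:three_lines}. Every $\sigma \in \Sym_n$ is a product of at most $n^2/2$ adjacent transpositions. Thus,
\[
	\lvert \Phi(\zeta) \rvert \leq M^{n/4}\, \lvert \Phi(\zeta_{\sigma(1)}, \dots, \zeta_{\sigma(n)}) \rvert \qquad \text{for all } \zeta \in \cT_n\ .
\]
It follows that $\int_{D_{\bj}} \lvert \Phi \rvert^2 \leq M^{n/2} \int_{D_{\bj'}} \lvert \Phi \rvert^2$ for each of the $N_{\bj}$ rearrangements $\bj'$ of~$\bj$. A point of $\C$ lies in at most two of the discs $D_j$, so a point of $\cT_n$ lies in at most $2^n$ of the polydiscs. Summing over $\bj'$ and using \eqref{eqn:bergman} we obtain
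\[
	N_{\bj} \int_{D_{\bj}} \lvert \Phi \rvert^2 \leq M^{n/2}\, 2^n\, (2r)^n\, \lVert \Phi \rVert_{\Har}^2\ . \qedhere
\]
\end{proof}

Recall that a linear map $T$ from a normed space to a Hilbert space is \emph{nuclear} if $T = \sum_i \ell_i(\,\cdot\,)\, \xi_i$ for bounded functionals $\ell_i$ and vectors $\xi_i$ with $\sum_i \lVert \ell_i \rVert \lVert \xi_i \rVert < \infty$. The infimum of these sums is the nuclear norm $\lVert T \rVert_1$. It is countably subadditive and satisfies $\lVert T' T T'' \rVert_1 \leq \lVert T' \rVert \lVert T \rVert_1 \lVert T'' \rVert$.

\begin{lemma} \label{lem:restriction}
The restriction map $B_{\bj} \to L^2(C_{\bj}, \cK^{\otimes n})$ has nuclear norm at most $(2d)^n (\pi r)^{-n/2}$.
\end{lemma}

\begin{proof}
The functions $b_l(\zeta) = \big( \frac{l+1}{\pi r^2} \big)^{1/2} \big( \frac{\zeta - jr}{r} \big)^l$ for $l \geq 0$ form an orthonormal basis of the square integrable holomorphic functions on $D_j$. We have
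\[
	\int_{I_j} \lvert b_l(\theta) \rvert^2\, d\theta = \frac{l+1}{2l+1} \cdot \frac{4^{-l}}{\pi r} \leq \frac{4^{-l}}{\pi r}\ ,
\]
hence $\sum_l \lVert b_l \rVert_{L^2(I_j)} \leq 2 (\pi r)^{-1/2}$. Now expand in the orthonormal basis of $B_{\bj}$ given by the tensor products of the functions $b_l\, e_\alpha$.
\end{proof}

Let $P_0$ be the energy, i.e.\ multiplication by $\sum_k \mass_k \cosh \theta_k$, where $\mass_k$ acts on the $k$th tensor factor. It commutes with $\rho^{(n)}$ by a) and d) of Def.~\ref{def:S}. We can now prove the main result of this section.

\begin{theorem} \label{thm:hardy}
For $t \geq 1/m$ the map $\Har_n \to \cH_n$, $\Phi \mapsto e^{-tP_0} \Phi$ is nuclear. Its nuclear norm is at most
\[
	2 \left( \frac{80\, d\, M^{1/4}}{\kappa}\, e^{-mt} \right)^n\ .
\]
\end{theorem}

\begin{proof}
Let $\bj \in J_n$. Since $\cosh \theta \geq 1 + \theta^2/2$ and $mt \geq 1$, multiplication by $e^{-tP_0}$ has norm at most $e^{-nmt} y_{j_1} \cdots y_{j_n}$ on $L^2(C_{\bj}, \cK^{\otimes n})$. The map $\tau_{\bj}\, e^{-tP_0}$ on $\Har_n$ is the composition of the map in Lemma~\ref{lem:complex_law}, the map in Lemma~\ref{lem:restriction} and this multiplication. The powers of $r$ cancel, and we get
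\[
	\lVert \tau_{\bj}\, e^{-tP_0} \rVert_1 \leq \left( \frac{4\, d\, M^{1/4}}{\sqrt{\pi}}\, e^{-mt} \right)^n y_{j_1} \cdots y_{j_n}\ .
\]
By \eqref{eqn:resolution} we have $e^{-tP_0} = \sum_{\bj \in J_n} \tau_{\bj}^* \tau_{\bj}\, e^{-tP_0}$ with $\lVert \tau_{\bj}^* \rVert \leq 1$. The claim follows from Lemma~\ref{lem:count}, because $4 \cdot 35/\sqrt{\pi} < 80$.
\end{proof}

\section{Local Observables} \label{sec:local}
In this section we show that $\Xi_n(s)$ factors through $\Har_n$ with a norm that grows at most exponentially in $n$. Thm.~\ref{thm:hardy} then yields modular nuclearity, from which we derive the remaining parts of Thm.~\ref{thm:main}.

\subsection{The wedge algebra of an $S$-matrix}
Let $\Omega = 1 \in \cH_0$ and let $\omega = \langle \Omega, \,\cdot\, \Omega \rangle$. The Poincar\'e group acts unitarily on $\cH$. Boosts shift all rapidities by the same amount, and the translation $U(x)$ acts on $\cH_n$ by multiplication with $\prod_k \exp\big( i \mass_k (x^0 \cosh \theta_k - x^1 \sinh \theta_k) \big)$. The spatial translation $U_s = U(0,s)$ is thus given by $u_s^{\otimes n}$, where $u_s(\theta) = e^{-is\mass \sinh \theta}$. For $s \geq 0$ and $0 \leq \lambda \leq \pi$ we have
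\begin{equation} \label{eqn:damping}
	\lVert u_s(\theta - i\lambda) \rVert = e^{-sm \sin \lambda \cosh \theta} \quad , \quad u_s(\theta - \tfrac{i\pi}{2}) = e^{-s \mass \cosh \theta}\ .
\end{equation}

For $g \in \cH_1$ and $\Psi \in \cH_1^{\otimes n}$ let $\langle g | \Psi \in \cH_1^{\otimes (n-1)}$ be the contraction with $g$ in the first tensor factor. It is antilinear in $g$. The annihilation operator is $z(g) \Psi = \sqrt{n}\, \langle g | \Psi$ for $\Psi \in \cH_n$. Its adjoint $z^\dagger(g) \colon \cH_{n-1} \to \cH_n$ has norm at most $\sqrt{n}\, \lVert g \rVert$.

On $\cH_1$ let $p = -i\, d/d\theta$ and $(Jg)_\alpha = \overline{g_{\bar\alpha}}$. Then $g \mapsto g^\sharp = J e^{-\pi p} g$ is an antilinear involution of $\dom(e^{-\pi p})$. Its fixed points form the real subspace $H$ of one-particle vectors localised in the left wedge. This is the closure of the space of vectors obtained from real test functions supported there. For $h \in H$ the field $\phi(h) = z^\dagger(h) + z(h)$ is essentially self-adjoint on the vectors of finite particle number. The algebra of the right wedge $W_R = \{ x \in \R^2 : x^1 > \lvert x^0 \rvert \}$ is the commutant
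\[
	\cM = \{ e^{i\phi(h)} : h \in H \}'\ .
\]
We write $\cM_a = U_a \cM U_a^*$ and $\cA(a,b) = \cM_a \cap \cM_b'$ for $a < b$. The algebra of a double cone of width $s$ is, by definition, the corresponding Poincar\'e transform of $\cA(0,s)$. These algebras form a local covariant net. We will use the following published results.

\begin{theorem} \label{thm:known}
Let $S$ be an $S$-matrix.
\begin{enumerate}[a)]
	\item \textup{(\cite{LS}, \cite[Sec.~3]{AL})} The vector $\Omega$ is cyclic and separating for $\cM$, and $U(x) \cM U(x)^* \subset \cM$ for $x \in \overline{W_R}$. The modular operator $\Delta$ of $(\cM, \Omega)$ acts on $\cH_n$ as $e^{2\pi (p_1 + \dots + p_n)}$.
	\item \textup{(\cite{BDL, BL})} If $\Xi(s)$ is nuclear for some $s>0$, then there is a type~I factor $\cN$ with $\cM_s \subset \cN \subset \cM$.
	\item \textup{(\cite{LS}, \cite[Sec.~3]{AL})} Suppose that all masses are equal and that $\Omega$ is cyclic for the algebra of some double cone. Then the incoming and the outgoing Haag-Ruelle states each span a dense subspace of $\cH$, and the scattering operator is the factorising one with two-particle $S$-matrix $S$.
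\end{enumerate}
\end{theorem}

\subsection{Analyticity of the wave functions}
We begin with a standard fact about bounded holomorphic multipliers.

\begin{lemma} \label{lem:multiplier}
Let $\lambda \in \R^n$ and $\Psi \in \dom(e^{\lambda \cdot p})$. Let $V$ be a bounded continuous $\End(\cK^{\otimes n})$-valued function on $\R^n - i[0,1]\lambda$, such that $w \mapsto V(\theta - w\lambda)$ is holomorphic on $0 < \im w < 1$ for each $\theta \in \R^n$. Then $V\Psi \in \dom(e^{\lambda \cdot p})$ and
\[
	e^{\lambda \cdot p}\, V \Psi = V(\,\cdot - i\lambda)\, e^{\lambda \cdot p}\, \Psi\ .
\]
\end{lemma}

\begin{proof}
By the spectral theorem a vector $\Psi$ lies in $\dom(e^{\lambda \cdot p})$ if and only if $w \mapsto e^{-iw\lambda \cdot p} \Psi$ extends from $\R$ to a bounded continuous function on $0 \leq \im w \leq 1$ that is holomorphic in the interior. Its value at $w = i$ is then $e^{\lambda \cdot p} \Psi$. For real $w$ we have $e^{-iw\lambda \cdot p}\, V\Psi = V(\,\cdot - w\lambda)\, e^{-iw\lambda \cdot p}\, \Psi$, and the right hand side has such an extension by dominated convergence.
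\end{proof}

Locality enters through the next lemma. As in \cite{Lechner08}, the commutator with the field gives analyticity in the first rapidity.

\begin{lemma} \label{lem:first_variable}
For each $s_0 > 0$ there is a constant $c \geq 1$ such that
\[
	\lVert e^{\kappa p_1} (U_{s_0} A \Omega)_n \rVert \leq c\, \lVert A \rVert \qquad \text{for all } A \in \cM \text{ and } n \geq 1\ .
\]
\end{lemma}

\begin{proof}
Let $\Psi_k = (A\Omega)_k$ and $\Psi_{-1} = 0$. For $h \in H$ the operator $A$ commutes with $e^{it\phi(h)}$. Hence $\langle \phi(h) \Phi, A\Omega \rangle = \langle \Phi, Ah \rangle$ for all $\Phi \in \cH_{n-1}$, which means that
\[
	z(h) \Psi_n + z^\dagger(h) \Psi_{n-2} = (Ah)_{n-1}\ .
\]
Every $g \in \dom(e^{-\pi p})$ has the form $g = h_1 + ih_2$ with $h_1, h_2 \in H$, and then $g^\sharp = h_1 - ih_2$. Therefore $z(g) \Psi_n = (A g^\sharp)_{n-1} - z^\dagger(g^\sharp) \Psi_{n-2}$, and
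\[
	\lVert \langle g | \Psi_n \rVert \leq \frac{1 + \sqrt{n-1}}{\sqrt{n}}\, \lVert A \rVert\, \lVert g^\sharp \rVert \leq 2\, \lVert A \rVert\, \lVert e^{-\pi p} g \rVert\ .
\]
Together with the trivial bound $\lVert \langle g | \Psi_n \rVert \leq \lVert A \rVert \lVert g \rVert$ this gives
\begin{equation} \label{eqn:contraction}
	\lVert \langle (1 + e^{\pi p}) f | \Psi_n \rVert \leq 3\, \lVert A \rVert\, \lVert f \rVert \qquad \text{for all } f \in \dom(e^{\pi p})\ .
\end{equation}

Let $u = u_{s_0}$ and $v(\theta) = u(\theta - i\kappa)^* = e^{is_0 \mass \sinh(\theta + i\kappa)}$. Consider the operator
\[
	K = \frac{e^{\kappa p}}{1 + e^{\pi p}}\; v
\]
on $\cH_1$. The first factor is a square integrable function of $p$, and by \eqref{eqn:damping} the second is a square integrable function of $\theta$. So $K$ is a Hilbert-Schmidt operator. For $g \in \dom(e^{\kappa p})$, Lemma~\ref{lem:multiplier} applied to $v$ yields
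\[
	u^* e^{\kappa p} g = e^{\kappa p} v g = (1 + e^{\pi p}) K g\ .
\]
Since $u$ is unitary, \eqref{eqn:contraction} now implies
\[
	\lVert \langle e^{\kappa p} g | u^{\otimes n} \Psi_n \rVert = \lVert \langle u^* e^{\kappa p} g | \Psi_n \rVert \leq 3\, \lVert A \rVert\, \lVert K g \rVert\ .
\]
Square this inequality and sum over an orthonormal basis of the spectral subspace of $p$ for $[-L,L]$. The result is
\[
	\lVert \chi_{[-L,L]}(p_1)\, e^{\kappa p_1}\, u^{\otimes n} \Psi_n \rVert \leq 3\, \lVert A \rVert\, \lVert K \rVert_{\rm HS}\ .
\]
Letting $L \to \infty$ proves the lemma with $c = \max(1, 3 \lVert K \rVert_{\rm HS})$.
\end{proof}

Denote by $\Xi_n(s) A$ the component of $\Xi(s) A = \Delta^{1/4} U_s A \Omega$ in $\cH_n$.

\begin{lemma} \label{lem:tube}
Let $s_0$ and $c$ be as in Lemma~\ref{lem:first_variable}. For $n \geq 1$ and $A \in \cM$ we have
\[
	\lVert \Xi_n(s_0) A \rVert_{\Har} \leq c\, M^{n/2}\, \lVert A \rVert\ .
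\]
\end{lemma}

\begin{proof}
Let $\Psi = (U_{s_0} A \Omega)_n$ and $\nu(\lambda) = \lVert e^{\lambda \cdot p} \Psi \rVert$. By H\"older's inequality for the Fourier transform of $\Psi$, the function $\nu$ is logarithmically convex on $\R^n$. Write $\one = (1, \dots, 1)$ and let $\epsilon_1, \dots, \epsilon_n$ be the standard basis of $\R^n$.

The operator $A' = U_{s_0} A U_{s_0}^*$ lies in $\cM$, so $\lVert \Delta^{1/2} A' \Omega \rVert = \lVert A'^* \Omega \rVert \leq \lVert A \rVert$. By Thm.~\ref{thm:known}~a) both $\nu(0)$ and $\nu(\pi \one)$ are at most $\lVert A \rVert$. Hence
\begin{equation} \label{eqn:diagonal}
	\nu(t \one) \leq \lVert A \rVert \qquad \text{for } 0 \leq t \leq \pi\ .
\end{equation}
Next we use \eqref{eqn:rep} to move $\theta_k$ to the front:
\[
	\Psi(\theta) = S_{k-1}(\theta_k - \theta_{k-1}) \cdots S_1(\theta_k - \theta_1)\, \Psi(\theta_k, \theta_1, \dots, \theta_{k-1}, \theta_{k+1}, \dots, \theta_n)\ .
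\]
Lemma~\ref{lem:multiplier} with $\lambda = \kappa \epsilon_k$ and Lemma~\ref{lem:first_variable} show that
\begin{equation} \label{eqn:axes}
	\nu(\kappa \epsilon_k) \leq c\, M^{k-1}\, \lVert A \rVert\ .
\end{equation}

Now let $\mu \in [-r,r]^n$. Put $w_k = (\mu_k + r)/\kappa$ and $w = 1 - \sum_k w_k$. Then $0 \leq w_k \leq 1/2n$, so $w \geq \frac12$ and $t = (\frac{\pi}{2} - r)/w$ lies in $[0,\pi]$. The point
\[
	\tfrac{\pi}{2} \one + \mu = w \cdot t \one + \sum_{k=1}^n w_k \cdot \kappa \epsilon_k
\]
is a convex combination of points covered by \eqref{eqn:diagonal} and \eqref{eqn:axes}. We conclude that
\[
	\lVert e^{\mu \cdot p}\, \Xi_n(s_0) A \rVert = \nu(\tfrac{\pi}{2} \one + \mu) \leq (c M^n)^{1-w}\, \lVert A \rVert \leq c\, M^{n/2}\, \lVert A \rVert\ . \qedhere
\]
\end{proof}

\subsection{Modular nuclearity}
The component $\Xi_0 = \Xi_0(s)$ is the rank one map $A \mapsto \omega(A) \Omega$, whose nuclear norm is $1$. The others are handled by combining the two halves of the paper.

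\begin{theorem} \label{thm:nuclearity}
The map $\Xi(s)$ is nuclear for every $s > s_*$. Moreover, $\lVert \Xi(s) - \Xi_0 \rVert_1 = O(e^{-ms})$ as $s \to \infty$.
\end{theorem}

\begin{proof}
Write $s = s_0 + t$ with $s_0 > 0$ and $t > s_*$. Note that $mt > 1$, since $80/\kappa > e$. Lemma~\ref{lem:multiplier} with $V = u_t^{\otimes n}$ and $\lambda = \frac{\pi}{2} \one$, together with \eqref{eqn:damping}, gives
\[
	\Xi_n(s) = e^{-tP_0}\, \Xi_n(s_0)\ .
\]
By Lemma~\ref{lem:tube} and Thm.~\ref{thm:hardy} we obtain for all $n \geq 1$
\[
	\lVert \Xi_n(s) \rVert_1 \leq 2c \left( \frac{80\, d\, M^{3/4}}{\kappa}\, e^{-mt} \right)^n \leq 2c\, e^{-nm(t - s_*)}\ ,
\]
where $c$ depends on $s_0$ but not on $n$ or $t$. This is a convergent geometric series. Keeping $s_0$ fixed and letting $t \to \infty$ proves the second statement.
\end{proof}

\subsection{From nuclearity to local observables}
The passage from modular nuclearity to cyclicity of the vacuum is known \cite{Lechner08, AL}. We include a proof, as only large distances are at our disposal. Its additivity step follows M\"uger \cite{Mueger}, and the comparison of the vacuum with a product state is in the spirit of \cite{BDL, HS}.

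\begin{theorem} \label{thm:cyclic}
For every $s > s_*$ the vacuum is cyclic for $\cA(0,s)$.
\end{theorem}

\begin{proof}
Choose $s'$ with $s_* < s' < s$ and let $\delta = (s-s')/2$. Let $\cB$ be the $*$-algebra generated by all spacetime translates of $\cA(\delta, \delta + s')$, and let $Q \in \cB'$ be the projection onto $\overline{\cB\Omega}$. Small translates of $\cA(\delta, \delta + s')$ lie in $\cA(0,s)$. Since $U$ satisfies the spectrum condition, the Reeh-Schlieder argument shows that every vector orthogonal to $\cA(0,s)\Omega$ is orthogonal to $\cB\Omega$. It therefore suffices to prove $Q = 1$.

We have $Q \in \cA(a, a+s')' = \cM_a' \vee \cM_{a+s'}$ for all $a \in \R$. Suppose that $a_1 \leq a_2 < b_1 \leq b_2$ and $b_1 - a_2 > s_*$. By Thm.~\ref{thm:nuclearity} and Thm.~\ref{thm:known}~b) there is a type~I factor between $\cM_{b_1}$ and $\cM_{a_2}$. It splits $\cH$ into a tensor product, with $\cM_{a_1}' \subset \cM_{a_2}'$ acting on the first factor and $\cM_{b_2} \subset \cM_{b_1}$ on the second. The commutation theorem for tensor products then gives
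\[
	(\cM_{a_1}' \vee \cM_{b_1}) \cap (\cM_{a_2}' \vee \cM_{b_2}) = \cM_{a_1}' \vee \cM_{b_2}\ .
\]
Applying this repeatedly, in steps shorter than $s' - s_*$, we find that for all $L \geq s'$
\[
	Q \in \cM' \vee \cM_L \cong \cM' \mathbin{\bar\otimes} \cM_L\ .
\]

Let $\varepsilon_L = \lVert \Xi(L) - \Xi_0 \rVert_1$. For $Y \in \cM'$ and $X = U_L A U_L^* \in \cM_L$ we have
\[
	\omega(YX) - \omega(Y)\, \omega(X) = \langle \Delta^{-1/4} Y^* \Omega, (\Xi(L) - \Xi_0) A \rangle
\]
and $\lVert \Delta^{-1/4} Y^* \Omega \rVert \leq \lVert Y \rVert$. A nuclear decomposition of $\Xi(L) - \Xi_0$ thus expresses $\omega - \omega \otimes \omega$ as a sum of products of bounded functionals, and shows that its norm on the minimal tensor product of $\cM'$ and $\cM_L$ is at most $\varepsilon_L$. Both states are normal, so by Kaplansky's density theorem the same bound holds on $\cM' \mathbin{\bar\otimes} \cM_L$.

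Put $Q_L = (\id \otimes\, \omega)(Q) \in \cM'$. Then $0 \leq Q_L \leq 1$ and
\begin{equation} \label{eqn:slice}
	\lvert \omega(Y^* Q Y) - \omega(Y^* Q_L Y) \rvert \leq \varepsilon_L \lVert Y \rVert^2 \qquad \text{for all } Y \in \cM'\ .
\end{equation}
We have $\varepsilon_L \to 0$ by Thm.~\ref{thm:nuclearity}. Taking $Y = 1$ and using $Q\Omega = \Omega$ we see that $Q_L \Omega \to \Omega$. Since $Q_L$ commutes with $\cM$ and $\cM\Omega$ is dense, $Q_L \to 1$ strongly. Now \eqref{eqn:slice} implies $\lVert Q Y \Omega \rVert = \lVert Y \Omega \rVert$ for all $Y \in \cM'$. As $\cM'\Omega$ is dense, $Q = 1$.
\end{proof}

Combining this with Thm.~\ref{thm:known}~c) we obtain:

\begin{corollary} \label{cor:scattering}
Every regular $S$-matrix with a single mass value is the two-particle $S$-matrix of an asymptotically complete local quantum field theory on two-dimensional Minkowski space.
\end{corollary}

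It remains to treat the $O(N)$ sigma models. Let $N \geq 3$, let $\cK = \C^N$ with $\bar\alpha = \alpha$ and all masses equal, and put $\beta = 1/(N-2)$. The $S$-matrix found in \cite{ZZ} is
\[
	S(\zeta) = G(\zeta)\, G(i\pi - \zeta) \left( T - \frac{2\pi i \beta}{\zeta}\, \id - \frac{2\pi i \beta}{i\pi - \zeta}\, E \right)\ .
\]
Here $T$ is the tensor flip, $E(e_\alpha \otimes e_\gamma) = \delta_{\alpha\gamma} \sum_\eta e_\eta \otimes e_\eta$ and
\[
	G(\zeta) = \frac{\Gamma(\beta + w)\, \Gamma(\frac12 + w)}{\Gamma(\frac12 + \beta + w)\, \Gamma(w)} \qquad \text{with } w = \frac{\zeta}{2\pi i}\ .
\]
It satisfies conditions a)--d) of Def.~\ref{def:S} (see \cite{ZZ, LS}). Its value at zero is $-\id$, the $R$-matrix of the exponential functor $F^{W}$ with $W = \C^N$ from \cite{Pennig}.

\begin{corollary} \label{cor:ON}
For every $N \geq 3$ the model with the $O(N)$ sigma model $S$-matrix satisfies modular nuclearity above a finite distance. Its vacuum is cyclic for the algebras of all sufficiently wide double cones, it is asymptotically complete, and its two-particle $S$-matrix is the given one.
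\end{corollary}

\begin{proof}
We only have to check regularity. The function $G$ is holomorphic for $\im \zeta > -\min(\pi, 2\pi\beta)$ and vanishes at $\zeta = 0$. Hence the poles at $0$ and $i\pi$ in the formula for $S$ cancel. By Stirling's formula $G(\zeta) \to 1$ as $\lvert \operatorname{Re} \zeta \rvert \to \infty$, uniformly on horizontal strips. Thus, $S$ is regular with $\kappa = \pi/(N-1)$.
\end{proof}

\begin{remark}
We make no claim about double cones of width at most $s_*$, and we have not tried to optimise this constant. Since $\lVert \Xi_n(s) \rVert \leq e^{-nms}$ for every $s > 0$, the threshold comes entirely from the exponential count of modes in Sec.~\ref{sec:functor}. That count does not use the Thoma parameters of $S(0)$. Whether a finer one gives nuclearity at all distances for the $O(N)$ models remains open, as does the comparison of the theories constructed here with the continuum limit of the lattice models.
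\end{remark}

\begin{thebibliography}{99}

\bibitem{AL}
S.~Alazzawi and G.~Lechner.
Inverse scattering and local observable algebras in integrable quantum field theories.
\emph{Comm. Math. Phys.}, 354:913--956, 2017.

\bibitem{BDL}
D.~Buchholz, C.~D'Antoni, and R.~Longo.
Nuclear maps and modular structures. I. General properties.
\emph{J. Funct. Anal.}, 88:233--250, 1990.

\bibitem{BL}
D.~Buchholz and G.~Lechner.
Modular nuclearity and localization.
\emph{Ann. Henri Poincar\'e}, 5:1065--1080, 2004.

\bibitem{HS}
S.~Hollands and K.~Sanders.
\emph{Entanglement Measures and Their Properties in Quantum Field Theory}.
SpringerBriefs in Mathematical Physics, Springer, 2018.

\bibitem{Lechner05}
G.~Lechner.
On the existence of local observables in theories with a factorizing $S$-matrix.
\emph{J. Phys. A}, 38:3045--3056, 2005.

\bibitem{Lechner08}
G.~Lechner.
Construction of quantum field theories with factorizing $S$-matrices.
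\emph{Comm. Math. Phys.}, 277:821--860, 2008.

\bibitem{LPW}
G.~Lechner, U.~Pennig, and S.~Wood.
Yang-Baxter representations of the infinite symmetric group.
\emph{Adv. Math.}, 355:106769, 2019.

\bibitem{LS}
G.~Lechner and C.~Sch\"utzenhofer.
Towards an operator-algebraic construction of integrable global gauge theories.
\emph{Ann. Henri Poincar\'e}, 15:645--678, 2014.

\bibitem{LM}
A.~Liguori and M.~Mintchev.
Fock representations of quantum fields with generalized statistics.
\emph{Comm. Math. Phys.}, 169:635--652, 1995.

\bibitem{Mueger}
M.~M\"uger.
Superselection structure of massive quantum field theories in $1+1$ dimensions.
\emph{Rev. Math. Phys.}, 10:1147--1170, 1998.

\bibitem{Pennig}
U.~Pennig.
Exponential functors, $R$-matrices and twists.
arXiv preprint, April 2018.

\bibitem{Schroer}
B.~Schroer.
Modular localization and the bootstrap-formfactor program.
\emph{Nuclear Phys. B}, 499:547--568, 1997.

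\bibitem{Tanimoto}
Y.~Tanimoto.
Construction of two-dimensional quantum field models through Longo-Witten endomorphisms.
\emph{Forum Math. Sigma}, 2:e7, 2014.

\bibitem{ZZ}
A.~B. Zamolodchikov and Al.~B. Zamolodchikov.
Factorized $S$-matrices in two dimensions as the exact solutions of certain relativistic quantum field theory models.
\emph{Ann. Physics}, 120:253--291, 1979.

\end{thebibliography}

\end{document}
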